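# Absorbing sets and time-periodic flows for the three-dimensional compressible Navier–Stokes equations with γ > 11/8

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a viscous isentropic gas in a smooth bounded domain of $\mathbb R^3$ with no-slip walls, driven by a bounded force of any size. Bounded absorbing sets, time-periodic solutions and global attractors were known to exist for adiabatic exponents $\gamma>5/3$, a range that contains no physical gas. We prove all three for $\gamma>11/8$. This covers monatomic gases ($\gamma=5/3$), air ($\gamma=7/5$) and the whole Lions–Feireisl range $\gamma>3/2$.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded domain with smooth boundary. We study

$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p=\operatorname{div}S+\rho f,\qquad u|_{\partial\Omega}=0. \tag{1.1}
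$$

Here $p=a\rho^\gamma$ with $a>0$, and $f$ is measurable with $|f|\le F$. The viscous stress is $S=S(u)=\mu(\nabla u+\nabla u^T)+\mu'(\operatorname{div}u)\mathbb I$, with $\mu>0$ and $\mu+\mu'\ge0$. The energy is

$$E(t)=\int_\Omega \tfrac12\rho|u|^2+P(\rho)\,dx,\qquad P(\rho)=\frac{a}{\gamma-1}\rho^\gamma .$$

A *weak solution* on an open interval $J$ is a pair with $\rho\ge0$, $E\in L^\infty_{\rm loc}(J)$ and $u\in L^2_{\rm loc}(J;H^1_0)$ such that:

- the continuity equation holds in $\mathcal D'(J\times\mathbb R^3)$ after extension by zero;
- the momentum equation holds in $\mathcal D'(J\times\Omega)$;
- the energy inequality holds in $\mathcal D'(J)$:

$$E'+\int_\Omega S:\nabla u\le\int_\Omega\rho f\cdot u. \tag{1.2}$$

The mass $M=\int\rho$ is constant. We use the representatives of $\rho$ and $\rho u$ that are weakly continuous in time. A solution is *renormalized* if

$$\partial_t\Psi(\rho)+\operatorname{div}(\Psi(\rho)u)+(\rho\Psi'(\rho)-\Psi(\rho))\operatorname{div}u=0$$

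in $\mathcal D'(J\times\mathbb R^3)$ for every $\Psi\in C^1[0,\infty)$ whose derivative has compact support.

### Previous results

Weak solutions of the initial-value problem exist for $\gamma>3/2$, by Lions [Li] and Feireisl, Novotný and Petzeltová [FNP]. For $f=0$, recent preprints reach $\gamma>4/3$ on the torus (Hong, Peng and Zhu [HPZ], who also announce other domains) and $\gamma>9/8$ on $\mathbb R^3$ (Liu and Zhang [LZ]).

The long-time theory of forced flows has needed larger exponents. Time-periodic solutions were first constructed by Feireisl, Matušů-Nečasová, Petzeltová and Straškraba [FMPS]. Absorbing sets and asymptotic compactness are due to Feireisl and Petzeltová [FP1, FP2]. Feireisl's ICM survey [Fe2, Theorems 3.1, 3.2, 5.1] gives absorbing sets, periodic solutions and attractors for $\gamma>5/3$, and notes that this range "does not include any physically relevant case".

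For $\gamma=5/3$, absorbing sets are known when the mass is small [WW]. Periodic solutions are also known for heat-conducting fluids [FMNP], where the entropy balance supplies an additional estimate. To my knowledge, $5/3$ has remained the threshold for (1.1) with general mass and force.

### New results

In all three theorems, $\gamma>11/8$, while $M>0$ and $F\ge0$ are arbitrary.

**Theorem 1 (absorbing set).** *There is $R=R(\Omega,a,\gamma,\mu,\mu',M,F)$ such that every weak solution of mass $M$ on an interval $J$ satisfies*

$$\sqrt{E(t)}\le R+\big(\sqrt{E(s)}-(t-s)\big)_+\quad\text{for almost all }s<t\text{ in }J .$$

**Theorem 2 (periodic solutions).** *If $f$ is $T$-periodic in time, then (1.1) has a $T$-periodic renormalized weak solution of mass $M$.*

**Theorem 3 (attractor).** *Let $f=f(x)$. Let $\mathfrak A$ be the set of values $(\rho,\rho u)(0)$ of renormalized weak solutions on $\mathbb R$ with mass $M$ and bounded energy. Then $\mathfrak A$ is nonempty and compact in $L^1\times H^{-2}$. Moreover,*

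$$\operatorname{dist}_{L^1\times H^{-2}}\big((\rho,\rho u)(t),\mathfrak A\big)\to0\qquad(t\to\infty),$$

*uniformly over renormalized weak solutions on $(0,\infty)$ with mass $M$ and $\operatorname{ess\,limsup}_{t\to0}E(t)\le E_0$, for each $E_0$.*

The range $\gamma\le11/8$ is not settled here. Our proof also uses the smoothness of $\partial\Omega$, whereas the results for $\gamma>5/3$ allow Lipschitz domains.

### Method and credit

We follow the "circular estimate" of Kreml, Mácha, Nečasová and Trifunović [KMNT] for a two-dimensional fluid coupled to a beam, which builds on [FMPS, FMNP]. One bounds the time average of the energy by a power $\mathcal E^{1-\sigma}$ of its supremum $\mathcal E$. The multipliers are built from the density and bounded by the mass alone. A separate piecewise linear multiplier treats the layer at the wall.

In three dimensions the obstacle is the kinetic energy. The dissipation is $O(\mathcal E^{1/2})$, so one needs

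$$\int\rho|u|^2\le\Lambda\|\nabla u\|_2^2\quad\text{with }\Lambda\ll\mathcal E^{1/2}.$$

For $\gamma\geq3/2$, mass and energy give $\Lambda\lesssim\|\rho\|_{3/2}\lesssim\mathcal E^{1/(3\gamma-3)}$. This is the origin of $5/3$. We use the fact that $\Lambda$ only has to be small *on average in time*, and we prove this with two multipliers for which the inertial terms have a good sign.

The first is an interaction multiplier of Morawetz type (compare [CKSTT]), reflected so that it vanishes at the wall. Related boundary multipliers are used for steady flows in [PW].

The second uses Serre's determinant method [Se]. The idea of capping the Hessian of the transport potential to pay for the viscous term is due to [HPZ], who work on the torus. We obtain the cap by a sup-inf convolution [LL] and localize the multiplier to thin ellipsoids along the wall. This gives a pressure estimate up to a no-slip boundary that is linear in $\mathcal E$.

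Sections 2–4 contain the new estimates. Sections 5–6 adapt known compactness and approximation arguments.

## 2. Two multiplier estimates

From now on we allow an artificial pressure:

$$p=a\rho^\gamma+\delta\rho^\beta,\qquad P=\frac{a\rho^\gamma}{\gamma-1}+\frac{\delta\rho^\beta}{\beta-1},\qquad \beta=\gamma+4,\quad 0\le\delta\le1 .$$

In Sections 2–4, constants depend only on $\Omega,a,\gamma,\mu,\mu',M,F$. In particular they do not depend on $\delta$.

Fix a weak solution on $(0,3)$ with

$$E\le\mathcal E\ \text{ a.e.},\qquad \mathcal E\ge1,\qquad D:=\int_0^3\!\!\int_\Omega|\nabla u|^2<\infty .$$

Put $I=(1,2)$, and fix $\eta\in C_c^\infty(0,3)$ with $0\le\eta\le1$ and $\eta=1$ on $I$. Write $\Pi=\rho u\otimes u+p\mathbb I$, so that $\int_\Omega|\Pi|\le C\mathcal E$.

Fix $d\in C^\infty(\mathbb R^3)$ with $\Omega=\{d>0\}$, $\nabla d\ne0$ on $\partial\Omega$, and $|d|,|\nabla d|,\|\nabla^2d\|\le1$. Then $|\{0<d<h\}|\le Ch$.

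For every Lipschitz field $\varphi(t,x)$ vanishing on $\partial\Omega$,

$$
\begin{aligned}
\iint\eta\,(\rho u\cdot\partial_t\varphi+\Pi:\nabla\varphi)
&=\iint\eta S:\nabla\varphi-\rho(\eta f+\eta'u)\cdot\varphi\\
&\le C\big(D^{1/2}\|\nabla\varphi\|_{L^2_{t,x}}+\mathcal E\|\varphi\|_\infty\big).
\end{aligned}\tag{2.1}
$$

Indeed, such a field can be approximated by smooth fields with compact spatial support whose first derivatives converge boundedly almost everywhere.

**Lemma 2.1 (wall layer).** *For $0<h\le2$,*

$$\iint_{\{d<h\}}\eta\;\Pi\nabla d\cdot\nabla d\le C\big(h\mathcal E+h^{1/2}D^{1/2}\big).$$

*Proof.* Take $\varphi=\min(d,h)\nabla d$ in (2.1). Then $|\varphi|\le h$ and $\nabla\varphi=1_{\{d<h\}}\nabla d\otimes\nabla d+O(h)$. Hence $\|\nabla\varphi\|_2\le Ch^{1/2}$, and the claim follows. ∎

**Lemma 2.2 (mass of balls).** *Let $m_r(t)=\sup_x\int_{B_r(x)}\rho(t,y)\,dy$. For $0<r\le1$,*

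$$\int_I m_r^{\gamma+1}\,dt\le Cr^{3\gamma-2}\big(\mathcal E+r^{-1/2}D^{1/2}\big).$$

*Proof.* Let $\omega$ be either $d$ or $e^{x_1}d$. Both functions vanish on $\partial\Omega$, and their gradients have no common zero in $\overline\Omega$. Put

$$G(s,s')=\sqrt{(s-s')^2+r^2}+\sqrt{(s+s')^2+r^2}.$$

This function is symmetric and convex, with $|G_s|\le2$, $0\le G_{ss}\le2/r$ and $G_s(0,s')=0$. Define

$$\varphi(t,x)=\nabla\omega(x)\int G_s(\omega(x),\omega(y))\rho(t,y)\,dy,\qquad
W(t,x)=\int G_{ss}(\omega(x),\omega(y))\rho(t,y)\,dy .$$

Then $\varphi$ vanishes on $\partial\Omega$, $|\varphi|\le CM$, and

$$\nabla\varphi=W\,\nabla\omega\otimes\nabla\omega+O(1).$$

Since $\int_\Omega\operatorname{div}\varphi=0$, we get $\int_\Omega W|\nabla\omega|^2\le C$. Together with $0\le W\le2M/r$, this gives $\|\nabla\varphi\|_2\le Cr^{-1/2}$.

Let $v=u\cdot\nabla\omega$. By the continuity equation,

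$$\partial_t\varphi=\nabla\omega(x)\int G_{ss'}(\omega(x),\omega(y))\,(\rho v)(t,y)\,dy .$$

This is bounded, so $\varphi$ is Lipschitz. Let primes on $\rho$ and $v$ denote evaluation at $y$. Symmetrizing in $x$ and $y$,

$$\int\rho u\cdot\partial_t\varphi+\rho v^2W\,dx
=\frac12\iint\rho\rho'\big(G_{ss}v^2+2G_{ss'}vv'+G_{s's'}v'^2\big)\,dx\,dy\ge0 .$$

Thus (2.1) yields $\iint\eta\,pW|\nabla\omega|^2\le C(\mathcal E+r^{-1/2}D^{1/2})$.

Now $W(t,x)\ge cr^{-1}\int_{B_{2r}(x)}\rho$. Adding the two choices of $\omega$, we obtain

$$\int_I\int_\Omega p(t,x)\int_{B_{2r}(x)}\rho(t,y)\,dy\,dx\,dt\le Cr\big(\mathcal E+r^{-1/2}D^{1/2}\big).$$

If a ball $B$ of radius $r$ has mass $m$ at time $t$, the inner double integral is at least $m\int_Ba\rho^\gamma\ge c\,m^{\gamma+1}r^{3-3\gamma}$. ∎

## 3. A pressure estimate up to the wall

**Proposition 3.1.** *For every $\gamma>1$ and $\lambda\ge1$,*

$$\int_I\int_{\{\rho>\lambda\}}p\le C\big(\mathcal E\lambda^{-1/4}+D^{1/2}\lambda^{-1/8}\big).$$

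The proof needs two lemmas. In them, $\nabla\theta$ and $\nabla^2\theta$ are space-time derivatives. The pointwise Hessian of a convex function is understood in Alexandrov's sense. It exists almost everywhere and is the density of the absolutely continuous part of the distributional Hessian.

**Lemma 3.2 (capped transport potential).** *Let $Y\subset\mathbb R^4$ be compact and convex with nonempty interior. Let $g\ge0$ have compact support and $\int g=|Y|$. For each $K>0$ there is a convex function $\theta$ on $\mathbb R\times\mathbb R^3$ such that:*

1. *$\nabla\theta\in Y$ almost everywhere;*
2. *$\theta-\frac K2|x|^2$ is concave in $x$;*
3. *at almost every point, either $\det\nabla^2\theta\ge g$ or $\Delta_x\theta\ge K$.*

*Proof.* By the theorems of Brenier and McCann [Vi, Theorems 2.12 and 4.8], there is a convex $\phi$ on $\mathbb R^4$ with $\nabla\phi\in Y$ and $\det\nabla^2\phi\ge g$ almost everywhere. Its gradient transports $g$ to Lebesgue measure on $Y$. Set

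$$\phi^+(t,y)=\sup_v\big\{\phi(t,y+v)-\tfrac K2|v|^2\big\},\qquad
\theta(t,x)=\inf_y\big\{\phi^+(t,y)+\tfrac K2|x-y|^2\big\}.$$

Both operations preserve convexity. They also preserve the inequality $\phi(z+z')-\phi(z)\le\max_{\xi\in Y}\xi\cdot z'$. So all three functions are Lipschitz, the extrema are attained, and (1) holds. Property (2) holds because $\theta-\frac K2|x|^2$ is an infimum of affine functions of $x$. Taking $v=x-y$ shows that $\theta\ge\phi$.

Fix a point $(t,x)$ where $\theta$ and $\phi$ are twice differentiable. If $\theta=\phi$ there, then $\nabla^2\theta\ge\nabla^2\phi\ge0$, which gives the first alternative of (3).

Otherwise, let $y$ attain the infimum and put $q(w)=\phi^+(t,y)+\frac K2|w-y|^2$. Then

$$q\ge\theta(t,\cdot)\ge\phi(t,\cdot),\qquad q(x)=\theta(t,x).$$

Since the supremum is attained, $q(w_0)=\phi(t,w_0)$ for some $w_0$, and $w_0\ne x$. The nonnegative convex function $q-\theta(t,\cdot)$ vanishes at $x$ and $w_0$, hence on the segment between them. So the second derivative of $\theta$ at $(t,x)$ in that direction equals $K$, and $\Delta_x\theta\ge K$. ∎

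For a positive definite $3\times3$ matrix $H$, write $|x|_H^2=Hx\cdot x$.

**Lemma 3.3 (one ellipsoid).** *There is an absolute constant $c_1>0$ with the following property. Let $Q=\{|x-x_0|_H<1\}$, and suppose its concentric dilate $3Q$ lies in $\Omega$. Put $K=c_1(\lambda/(M|Q|))^{1/3}$, and assume $K\ge\|H\|$. Then*

$$
\begin{aligned}
K\int_I\int_{Q\cap\{\rho>\lambda\}}p\le{}& C\int_0^3\!\!\int_{3Q}\Big(\eta\,\Pi:H+\|H\|^{1/2}\rho(|u|+F)\Big)\\
&+C\big(K\|H\||Q|\big)^{1/2}\|\nabla u\|_{L^2((0,3)\times3Q)} .
\end{aligned}\tag{3.1}
$$

*Proof.* Take $x_0=0$. Let $Z=(I\times Q)\cap\{\rho>\lambda\}$ and $X=\iint_Zp$. We may assume $X>0$. Apply Lemma 3.2 with

$$g=K^4\lambda^{-1}p\,1_Z,\qquad Y=[-L,L]\times H^{1/2}\overline B_1 ,$$

where $L$ is determined by $|Y|=K^4X/\lambda$. Since $|Y|=2L|B_1|^2/|Q|$,

$$LM\le c_1^3KX. \tag{3.2}$$

*Lower bound.* The matrix

$$A=\begin{pmatrix}\rho&\rho u^T\\ \rho u&\Pi\end{pmatrix}=\rho\,(1,u)\otimes(1,u)+p\operatorname{diag}(0,1,1,1)$$

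is nonnegative, and $\det A=\rho p^3$. We have $A:\nabla^2\theta\ge p\Delta_x\theta$. By the arithmetic–geometric mean inequality, we also have $A:\nabla^2\theta\ge4(\det A\,\det\nabla^2\theta)^{1/4}$. In either case of Lemma 3.2(3), it follows that $A:\nabla^2\theta\ge Kp$ almost everywhere on $Z$. Hence

$$KX\le\int_I\int_QA:\nabla^2\theta. \tag{3.3}$$

Mollification preserves convexity and properties (1) and (2), and the mollified Hessians converge almost everywhere. By Fatou's lemma, it suffices to bound the right side of (3.3) for smooth convex $\theta$ satisfying (1) and (2).

*Localization.* Fix a smooth convex $\Gamma$ with $\Gamma=0$ on $(-\infty,-3]$ and $\Gamma'=1$ on $[-2,\infty)$. Put

$$w=\theta(t,x)-\theta(t,0)-|x|_H^2,\qquad\Theta=\Gamma(w).$$

By (1), $|\theta(t,x)-\theta(t,0)|\le|x|_H$. So $w\ge-2$ on $Q$, and $\Theta=0$ for $|x|_H\ge5/2$. Since $\nabla^2\Theta\ge\Gamma'(w)\nabla^2w$ and $0\le\Gamma'\le1$,

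$$A:\nabla^2\Theta\ge1_Q\,A:\nabla^2\theta-\rho\,\theta_{tt}(t,0)-2\cdot1_{3Q}\,\Pi:H. \tag{3.4}$$

Here $\theta_{tt}\ge0$, and conservation of mass gives $\iint\rho\,\theta_{tt}(t,0)\le2LM$.

Test the continuity equation with $\eta\Theta_t$ and the momentum equation with $\eta\nabla_x\Theta$. Adding the results gives

$$\iint\eta A:\nabla^2\Theta=\iint\eta S:\nabla_x^2\Theta-\eta'\rho\,\Theta_t-\rho(\eta f+\eta'u)\cdot\nabla_x\Theta. \tag{3.5}$$

On $3Q$ we have

$$|\Theta_t|\le2L,\qquad|\nabla_x\Theta|\le C\|H\|^{1/2},\qquad|\nabla_x^2\Theta|\le C(\Delta_x\theta+\|H\|).$$

The divergence theorem gives

$$\int_{3Q}\Delta_x\theta\,dx\le\|H\|^{1/2}\operatorname{area}(\partial(3Q))\le C\|H\||Q|.$$

Since $0\le\Delta_x\theta\le3K$ and $\|H\|\le K$, we get $\|\nabla_x^2\Theta\|_2^2\le CK\|H\||Q|$.

Combining (3.3)–(3.5), we find that $KX$ is at most $C_0LM$ plus the right side of (3.1), with $C_0$ absolute. By (3.2), the term $C_0LM$ can be absorbed if $C_0c_1^3\le1/2$. ∎

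*Proof of Proposition 3.1.* For dyadic $h\le1$, let $\Omega_h=\{h/2<d\le h\}$ and

$$H_x=10^4\big(h^{-1}\mathbb I+h^{-2}\nabla d(x)\otimes\nabla d(x)\big),\qquad Q_x=\{y:|y-x|_{H_x}<1\}.$$

Let $x\in\Omega_h$. Since $d+|\nabla d|^2\ge c$ on $\overline\Omega$, the axes of $Q_x$ are comparable to $h^{1/2},h^{1/2},h$. Thus $|Q_x|\simeq h^2$ and $\|H_x\|\simeq h^{-2}$.

For $y\in3Q_x$, Taylor's formula gives

$$|d(y)-d(x)|<h/4,\qquad|\nabla d(y)-\nabla d(x)|\le0.03\,h^{1/2}.$$

Hence $3Q_x\subset\{0<d<2h\}$, and the norms $|\cdot|_{H_x}$ and $|\cdot|_{H_y}$ agree within a factor $1.03$.

Choose a maximal family of points $x\in\Omega_h$ for which the sets $\frac14Q_x$ are disjoint. By the comparison of norms, the $Q_x$ cover $\Omega_h$. By comparing volumes, the $3Q_x$ have bounded overlap. In particular $\sum|Q_x|\le Ch$.

For these ellipsoids, $K\simeq K_h:=\lambda^{1/3}h^{-2/3}$. So Lemma 3.3 applies whenever $h\ge h_0:=C_1\lambda^{-1/4}$, with $C_1$ large. At points $y\in3Q_x$,

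$$\Pi:H_x\le C\big(h^{-1}\operatorname{tr}\Pi+h^{-2}\,\Pi\nabla d(y)\cdot\nabla d(y)\big).$$

Sum (3.1) over the family, using Lemma 2.1 and the Cauchy–Schwarz inequality. Since $K_h\ge ch^{-2}$,

$$
\begin{aligned}
\int_I\int_{\Omega_h\cap\{\rho>\lambda\}}p
&\le\frac C{K_h}\Big(h^{-1}\mathcal E+h^{-3/2}D^{1/2}+(K_h/h)^{1/2}D^{1/2}\Big)\\
&\le C\Big(\mathcal E(\lambda h)^{-1/3}+D^{1/2}(\lambda h)^{-1/6}\Big).
\end{aligned}
$$

The sum over dyadic $h\ge h_0$ is at most $C(\mathcal E\lambda^{-1/4}+D^{1/2}\lambda^{-1/8})$.

The remaining points lie in $\{d<h_0\}$. If $\lambda$ is large, then $|\nabla d|\ge c$ there, and Lemma 2.1 gives the same bound. For bounded $\lambda$, the proposition follows from $\int p\le C\mathcal E$. ∎

## 4. Closing the energy estimate

From now on $\gamma=11/8+\kappa$ with $\kappa>0$.

**Proposition 4.1.** *There is $\sigma=\sigma(\gamma)>0$ such that, if $D\le B\mathcal E^{1/2}$, then*

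$$\int_IE\,dt\le C_B\,\mathcal E^{1-\sigma}.$$

*Proof.* Constants in this proof may depend on $B$.

*Internal energy.* Apply Proposition 3.1 with $\lambda=\mathcal E^{1/(2\beta)}$. Since $p(\lambda)\le C\mathcal E^{1/2}$ and $P\le Cp$,

$$\int_I\int_\Omega P\le C\mathcal E^{1/2}+C\mathcal E^{1-1/(16\beta)} .$$

*Kinetic energy.* Now put

$$\tau=\min(\kappa,1),\qquad\lambda=\mathcal E^{2-\tau},\qquad r_0=\mathcal E^{-3/4}.$$

Split $\rho=\rho_1+\rho_2$, where $\rho_1=\rho1_{\{\rho\le\lambda\}}$. Let $V=(4\pi|x|)^{-1}*\rho_1$. If $\rho_1(t)\ne0$, then $V>0$ and

$$\int\frac{\rho_1}V|u|^2=\int\nabla V\cdot\nabla\frac{|u|^2}V\le\int|\nabla u|^2 .$$

Together with Sobolev's inequality, this gives

$$\int\rho|u|^2\le\Lambda(t)\|\nabla u\|_2^2,\qquad\Lambda(t)=\|V(t)\|_\infty+C\|\rho_2(t)\|_{3/2}. \tag{4.1}$$

To estimate $\rho_2$, apply Proposition 3.1 at the levels $\lambda_i=2^i\lambda$:

$$\int_I\int\rho_2^{3/2}\le C\sum_{i\ge0}\lambda_i^{-\kappa}\big(\mathcal E\lambda_i^{-1/8}+\mathcal E^{1/4}\big)
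\le C\mathcal E^{3/4+\tau/8-\kappa}.$$

Hence $\int_I\|\rho_2\|_{3/2}\,dt\le C\mathcal E^{1/2-7\kappa/12}$.

To estimate $V$, decompose the convolution into annuli:

$$\|V\|_\infty\le C\Big(\lambda r_0^2+M+\sum_{r_0\le r\le1,\ r\text{ dyadic}}\frac{m_r}r\Big).$$

Here $\lambda r_0^2=\mathcal E^{1/2-\tau}$. For $r_0\le r\le1$ we have $r^{-1/2}D^{1/2}\le C\mathcal E$ and $r^{2\gamma-3}\le r_0^{-1/4}=\mathcal E^{3/16}$. So Lemma 2.2 gives

$$\int_I\frac{m_r}r\,dt\le C\big(\mathcal Er^{2\gamma-3}\big)^{1/(\gamma+1)}\le C\mathcal E^{19/(16(\gamma+1))}.$$

The last exponent is less than $1/2$, because $\gamma+1>19/8$. The sum has $O(1+\log\mathcal E)$ terms. Therefore $\int_I\Lambda\,dt\le C\mathcal E^{1/2-2\sigma}$ for some $\sigma\in(0,1/(16\beta)]$.

Finally, take the geometric mean of (4.1) and the bound $\int\rho|u|^2\le2\mathcal E$. This yields

$$\int_I\int\rho|u|^2\le(2\mathcal E)^{1/2}\Big(\int_I\Lambda\Big)^{1/2}D^{1/2}\le C\mathcal E^{1-\sigma}.\qquad∎$$

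**Proof of Theorem 1, uniformly in $\delta\in[0,1]$.** Put $c_0=F\sqrt{2M}$ and $y=\sqrt E$. By (1.2), $E$ has a right-continuous representative such that, for all $s<t$,

$$E(t)+\mu\int_s^t\|\nabla u\|_2^2\le E(s)+c_0\int_s^ty. \tag{4.2}$$

In particular $y(t)\le y(s)+c_0(t-s)/2$.

We claim that there is $y_1\ge3+2c_0$ such that $y(s)\ge y_1$ implies $y(s+3)\le y(s)-3$.

Suppose that $y(s)\ge3+2c_0$ and $y(s+3)>y(s)-3$. On $(s,s+3)$ we have $E\le\mathcal E:=4y(s)^2$. Also $E(s)-E(s+3)\le6y(s)$, so (4.2) gives

$$\mu D\le3(1+c_0)\mathcal E^{1/2}.$$

By Proposition 4.1, some $t\in(s+1,s+2)$ satisfies $y(t)\le Cy(s)^{1-\sigma}$. Consequently

$$y(s)-3<y(s+3)\le Cy(s)^{1-\sigma}+c_0 .$$

This bounds $y(s)$ and proves the claim.

Thus $y(s+3)\le\max\{y(s)-3,\;y_1+2c_0\}$ whenever $s,s+3\in J$. Iterating gives the theorem with $R=y_1+4c_0+3$. ∎

## 5. Compactness

This section follows [Li, Fe1, FP2]. The one difference is that Proposition 3.1 replaces the hypothesis $\gamma>3/2$, as the corresponding estimate does on the torus in [HPZ].

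Put $\nu=2\mu+\mu'$, $\mathcal A=\nabla\Delta^{-1}$ and $\mathcal R=\nabla^2\Delta^{-1}$, with the operators acting on $\mathbb R^3$. We use three known facts.

**(a)** [DL] Let $0\le b\in L^2_{t,x}$, $u\in L^2H^1$ and $h\in L^1_{t,x}$ satisfy $\partial_tb+\operatorname{div}(bu)=h$. Then $b$ satisfies the renormalized equation with right side $\Psi'(b)h$.

**(b)** [Fe3, Chapter 4] The density of a renormalized weak solution is continuous in time with values in $L^1$.

**(c)** [CM; Li, Chapter 5] If $2<m<\infty$ and $1/\ell=1/2+1/m$, then

$$\|v\mathcal Rb-\mathcal R(vb)\|_{W^{1,\ell}}\le C\|v\|_{H^1}\|b\|_{L^m}.$$

For $k\ge1$ let $T_k(z)=kT_1(z/k)$. Here $T_1$ is smooth and concave, with $T_1(z)=z$ for $z\le1$ and $T_1=2$ for $z\ge3$. The function

$$L_k(z)=z\int_1^zT_k(s)s^{-2}\,ds$$

is convex and equals $z\log z$ for $z\le k$. Every renormalized solution satisfies

$$\frac d{dt}\int L_k(\rho)=-\int T_k(\rho)\operatorname{div}u. \tag{5.1}$$

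To see this, replace $T_k$ by $(T_k-\epsilon)_+$. Then $L_k$ becomes an admissible $\Psi$ plus a linear function. Integrate the renormalized equation and let $\epsilon\to0$.

**Lemma 5.1 (effective viscous flux).** *Let $J$ be a bounded interval. Let $3<m<\infty$, $1/s+1/m<5/6$ and $1<\alpha<\infty$. Suppose that, in $\mathcal D'(J\times\Omega)$,*

$$\partial_tj_n+\operatorname{div}(j_n\otimes u_n)+\nabla\pi_n=\operatorname{div}S(u_n)+g_n,\qquad
\partial_tb_n+\operatorname{div}(b_nu_n)=h_n+\operatorname{div}e_n .$$

*Assume that:*

- *$(u_n,j_n,\pi_n,g_n,h_n)\rightharpoonup(u,j,\pi,g,h)$ in $L^2H^1_0\times L^3L^s\times L^\alpha\times L^1\times L^2$;*
- *$b_n\rightharpoonup b$ in $L^{\alpha'}$, and $b_n$ is bounded in $L^\infty L^m$;*
- *either $e_n=0$, or $e_n\to0$ in $L^2$ and $j_n$ is bounded in $L^2$.*

*Then $j_n\to j$ and $b_n\to b$ in $L^2H^{-1}$, the limits satisfy the same equations with $e=0$, and*

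$$(\pi_n-\nu\operatorname{div}u_n)\,b_n\to(\pi-\nu\operatorname{div}u)\,b\quad\text{in }\mathcal D' .$$

*Proof.* Let $\ell$ be as in (c). The condition on $s$ and $m$ says that $L^s$ embeds compactly in $W^{-1,\ell'}\subset H^{-1}$. Since $\partial_tj_n$ is bounded in $L^1H^{-3}$, the Aubin–Lions–Simon lemma gives $j_n\to j$ in $L^2W^{-1,\ell'}$.

Since $\partial_tb_n$ is bounded in $L^2H^{-1}$, we have $b_n\to b$ in $C_{\rm weak}(\overline J;L^m)$, hence in $C(\overline J;H^{-1})$. So $j_n\otimes u_n$ and $b_nu_n$ converge weakly to $j\otimes u$ and $bu$. This gives the limit equations.

Fix $\chi\in C_c^\infty(J\times\Omega)$ and drop the index $n$. Put

$$B=\chi b,\qquad\tilde h=\chi h+b(\partial_t\chi+u\cdot\nabla\chi).$$

The assumed integrability allows the test function $\chi\mathcal AB$, by mollification. It gives

$$
\begin{aligned}
\iint\chi^2(\pi-\nu\operatorname{div}u)b={}&-\iint\chi j_i\big(u_k\mathcal R_{ik}B-\mathcal R_{ik}(u_kB)\big)-\iint\chi j\cdot\mathcal A(\tilde h+\chi\operatorname{div}e)\\
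&-\iint\big(j\,\partial_t\chi+(j\otimes u+\pi\mathbb I-S)\nabla\chi+\chi g\big)\cdot\mathcal AB\\
&+2\mu\iint B\,u\cdot\nabla\chi-(u\otimes\nabla\chi):\mathcal RB .
\end{aligned}
$$

This identity holds both for the sequence and for the limit. We check that each term on the right converges.

We have $\mathcal AB_n\to\mathcal AB$ uniformly on $J\times\Omega$, and $\mathcal RB_n\to\mathcal RB$ in $C(\overline J;H^{-1}(\Omega))$. This handles the last two lines. It also identifies the weak limit of the commutator.

By (c), the commutators converge weakly in $L^2W^{1,\ell}$. Also, $\chi\mathcal A\tilde h_n$ converges weakly in $L^2H^1_0$. Both are paired with the strongly convergent sequence $j_n$. The term containing $e_n$ tends to zero. The conclusion follows because the functions $\chi^2$ span $C_c^\infty$. ∎

**Proposition 5.2.** *Let $(\rho_n,u_n)$ be renormalized weak solutions with mass $M$, the same force $f$, and parameters $0\le\delta_n\to0$. Suppose that they are defined on intervals exhausting $\mathbb R$, and that $E_n\le R^2$ there. Then a subsequence converges to a renormalized weak solution on $\mathbb R$ with $\delta=0$ and $E\le R^2$. For every $t$,*

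$$(\rho_n,\rho_nu_n)(t)\to(\rho,\rho u)(t)\quad\text{in }L^1\times H^{-2}.$$

*Proof.* We work on bounded intervals $J$ and take diagonal subsequences. Bars denote weak limits.

*Step 1: bounds.* By (4.2), $u_n$ is bounded in $L^2H^1_0$. Proposition 3.1 gives $\iint_{\{\rho_n>\lambda\}}p_n\le C\lambda^{-1/8}$. Hence

$$\iint p_n\rho_n^\vartheta\le C_\vartheta\qquad(0<\vartheta<1/8).$$

It follows that $p_n$ is bounded in some $L^\alpha$ with $\alpha>1$, and that $\delta_n\rho_n^\beta\to0$ in $L^1$. Moreover $\rho_n$ is bounded in some $L^q$ with $q>3/2$, because $\gamma+1/8>3/2$.

Put $j_n=\rho_nu_n$ and $s=2q/(q+1)>6/5$. Since $\|j_n\|_s\le\|\rho_n\|_q^{1/2}\|\sqrt{\rho_n}u_n\|_2$, the sequence $j_n$ is bounded in $L^3L^s$.

The equations give $\rho_n\to\rho$ in $C_{\rm weak}L^\gamma$ and $j_n\to j$ in $C_{\rm weak}L^{2\gamma/(\gamma+1)}$. In particular $j_n(t)\to j(t)$ in $H^{-2}$. As $L^\gamma$ embeds compactly in $H^{-1}$, we have $j=\rho u$.

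Apply Lemma 5.1 with $m$ large and

$$b_n=T_k(\rho_n),\qquad h_n=h_{k,n}:=\big(T_k(\rho_n)-\rho_nT_k'(\rho_n)\big)\operatorname{div}u_n .$$

The limit satisfies (1.1) with pressure $a\overline{\rho^\gamma}$, and

$$a\big(\overline{\rho^\gamma T_k}-\overline{\rho^\gamma}\;\overline{T_k}\big)=\nu\big(\overline{T_k\operatorname{div}u}-\overline{T_k}\operatorname{div}u\big). \tag{5.2}$$

*Step 2: oscillations.* Let

$$O_k=\limsup_n\|T_k(\rho_n)-T_k(\rho)\|_{L^{\gamma+1}(J\times\Omega)}.$$

We have $|T_k(y)-T_k(z)|^{\gamma+1}\le(y^\gamma-z^\gamma)(T_k(y)-T_k(z))$. Convexity gives $\overline{\rho^\gamma}\ge\rho^\gamma$, and concavity gives $\overline{T_k}\le T_k(\rho)$. Thus (5.2) implies

$$aO_k^{\gamma+1}\le\nu\lim_n\iint\big(T_k(\rho_n)-\overline{T_k}\big)\operatorname{div}u_n. \tag{5.3}$$

By weak lower semicontinuity, $\|T_k(\rho)-\overline{T_k}\|_{\gamma+1}\le O_k$. So the right side of (5.3) is at most $CO_k$, and therefore $O_k\le C$.

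Both $T_k(\rho)$ and $\overline{T_k}$ are within $Ck^{1-\gamma}$ of $\rho$ in $L^1$. Since $\gamma+1>2$, interpolation gives

$$T_k(\rho)-\overline{T_k}\to0\quad\text{in }L^2\qquad(k\to\infty). \tag{5.4}$$

*Step 3: renormalization.* Suppose $\Psi'=0$ on $[N,\infty)$. By (a), $\overline{T_k}$ satisfies the renormalized equation with right side $\Psi'(\overline{T_k})\overline{h_k}$. We have

$$|h_{k,n}|\le T_k(\rho_n)1_{\{\rho_n\ge k\}}\,|\operatorname{div}u_n| .$$

Consider $T_k(\rho_n)1_{\{\rho_n\ge k\}}$ on the set $\{\overline{T_k}\le N\}$. Its $L^1$ norm is at most $Ck^{1-\gamma}$. The upper limit in $n$ of its $L^{\gamma+1}$ norm is at most $2O_k+CN$. Interpolation and Cauchy–Schwarz show that $\Psi'(\overline{T_k})\overline{h_k}\to0$ in $L^1$. Letting $k\to\infty$, we see that $\rho$ is renormalized. In particular (b) and (5.1), which use only the continuity equation, apply to $\rho$.

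*Step 4: strong convergence.* By (5.1) and the Arzelà–Ascoli theorem, we may assume that

$$\Phi_k(t)=\lim_n\int L_k(\rho_n(t))-L_k(\rho(t))\,dx$$

exists for all $t$ and $k$. By convexity, $\Phi_k\ge0$. By the $L^\gamma$ bound, $\Phi_k$ converges uniformly on $\mathbb R$ to the bounded function

$$\Phi(t)=\lim_n\int(\rho_n\log\rho_n-\rho\log\rho)(t)\,dx .$$

For $J=(t_1,t_2)$, (5.1) and (5.3) give

$$\Phi_k(t_2)-\Phi_k(t_1)+\frac a\nu O_k^{\gamma+1}\le\int_J\int\big(T_k(\rho)-\overline{T_k}\big)\operatorname{div}u .$$

Put $\zeta(t)=\limsup_n\|\rho_n-\rho\|_{L^1((t,t+1)\times\Omega)}$. For $J=(t,t+1)$ we have $\zeta(t)\le CO_k+Ck^{1-\gamma}$. Letting $k\to\infty$ and using (5.4), we find that $\Phi$ is nonincreasing and

$$c\,\zeta(t)^{\gamma+1}\le\Phi(t)-\Phi(t+1).$$

Since $\Phi$ is bounded, $\zeta(t)\to0$ as $t\to-\infty$.

For every $\epsilon>0$,

$$|y\log y-z\log z|\le\epsilon(1+y^\gamma+z^\gamma)+C_\epsilon|y-z| .$$

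Hence $\int_t^{t+1}\Phi\to0$ as $t\to-\infty$. As $\Phi$ is nonnegative and nonincreasing, $\Phi\equiv0$. Strict convexity of $z\log z$ now gives $\rho_n(t)\to\rho(t)$ in $L^1$ for every $t$.

By Step 1, the pressure and the internal energy then converge in $L^1(J\times\Omega)$. Since $j_n\to j$ in $L^2H^{-1}$, we also have $\int j_n\cdot u_n\to\int\rho|u|^2$ in $\mathcal D'(J)$. The dissipation is weakly lower semicontinuous, so (1.2) passes to the limit. ∎

## 6. Periodic solutions and the attractor

**Proposition 6.1.** *If $f$ is $T$-periodic and $0<\delta\le1$, there is a $T$-periodic renormalized weak solution of mass $M$.*

*Proof.* The scheme is of the type used in [FMPS, FNP, KMNT]. Constants may now depend on $\delta$ and $T$, and time integrals are over one period. Let $\rho_*=M/|\Omega|$. For $0<\varepsilon\le1$, consider

$$\partial_t\rho+\operatorname{div}(\rho u)=\varepsilon\Delta\rho+\varepsilon(\rho_*-\rho),\qquad\partial_n\rho|_{\partial\Omega}=0, \tag{6.1}$$

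$$\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\varepsilon(\nabla\rho\cdot\nabla)u+\varepsilon\rho u-\operatorname{div}S(u)=\rho f-\nabla p. \tag{6.2}$$

*Step 1: Galerkin solutions.* Take a sequence that is dense in $C_c^\infty(\Omega;\mathbb R^3)$ for the $C^1$ norm. Let $X_N$ be the span of its first $N$ elements.

Let $v$ be continuous and periodic with values in $X_N$, and consider (6.1) with velocity $v$. Its period map preserves nonnegative functions of mass $M$, and contracts $L^1$ distances by the factor $e^{-\varepsilon T}$. So there is a unique periodic solution $\rho=\rho[v]$. By linear parabolic theory, it lies in $W^{1,q}L^q\cap L^qW^{2,q}$ for all $q<\infty$. It depends continuously on $v$ and is bounded for bounded $v$. Comparison with spatially constant subsolutions gives

$$\rho\ge\varepsilon\rho_*T\exp\Big(-\varepsilon T-\int\|\operatorname{div}v\|_\infty\,dt\Big). \tag{6.3}$$

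In (6.2), use this $\rho$, replace the convective term by $\partial_k(\rho v_ku)$, and project onto $X_N$. This is a linear ordinary differential system for $u$. Testing with $u$ shows that the homogeneous system has no nonzero periodic solution. Hence there is a unique periodic solution $u[v]$, which is Lipschitz in time. The map $v\mapsto u[v]$ is continuous and compact.

Suppose $v=\vartheta u[v]$ with $0<\vartheta\le1$. Then $E_\vartheta=\int\frac12\rho|v|^2+\vartheta P(\rho)$ satisfies

$$E_\vartheta'+\int S(v):\nabla v+\varepsilon\int\Big(\tfrac12(\rho+\rho_*)|v|^2+\vartheta P'(\rho)(\rho-\rho_*)+\vartheta P''(\rho)|\nabla\rho|^2\Big)=\vartheta\int\rho f\cdot v. \tag{6.4}$$

Since $P'(\rho)(\rho-\rho_*)\ge P(\rho)-P(\rho_*)$, we get $E_\vartheta'+\varepsilon E_\vartheta\le C+c_0E_\vartheta^{1/2}$. By periodicity and (6.4),

$$\sup E_\vartheta+\iint|\nabla v|^2\le C_\varepsilon,$$

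uniformly in $\vartheta$ and $N$. With (6.3), this bounds $\sup_t\|v\|_{X_N}$ for fixed $N$. Schaefer's theorem gives a fixed point $u_N$, with density $\rho_N$.

Testing (6.1) with $\rho$ and with $\log\rho$ gives

$$\varepsilon\iint|\nabla\rho|^2+(\rho-\rho_*)^2=\iint\rho u\cdot\nabla\rho=-\frac12\iint\rho^2\operatorname{div}u,\qquad\iint\rho\operatorname{div}u\le0. \tag{6.5}$$

*Step 2: $N\to\infty$.* By (6.4) and (6.5), $\rho_N$ and $\rho_N^{\beta/2}$ are bounded in $L^2H^1\cap L^\infty L^2$. So $\rho_N$ is bounded in $L^{5\beta/3}$. By the Aubin–Lions lemma, a subsequence converges in $L^{\beta+1}$.

The limit solves (6.1) weakly, with $\rho u\in L^2$, so it can be tested with $\rho$. Thus it satisfies the identity in (6.5). The inequality in (6.5) passes to the limit directly. Comparing the identities for $\rho_N$ and $\rho$ shows that $\nabla\rho_N\to\nabla\rho$ in $L^2$.

For each $w\in\bigcup X_N$, the functions $t\mapsto\int\rho_Nu_N\cdot w$ are therefore equicontinuous. Hence $\rho_Nu_N\to\rho u$ in $C_{\rm weak}L^{2\beta/(\beta+1)}$, and so in $C_tH^{-1}$. These convergences give (6.2) in distributions. They also give (1.2), because the $\varepsilon$-term in (6.4) is nonnegative when $\int\rho=M$.

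*Step 3: a bound independent of $\varepsilon$.* Let $\mathcal E=1+\operatorname{ess\,sup}E$. By (1.2) and periodicity,

$$\|\nabla u\|_2\le C\mathcal E^{1/4},\qquad\mathcal E\le C\mathcal E^{1/2}+\frac1T\int E\,dt. \tag{6.6}$$

Also $\|\rho\|_{L^\infty L^4}\le C\mathcal E^{1/4}$. With (6.5), this gives $\varepsilon\|\nabla\rho\|_2\le\|\rho u\|_2\le C\mathcal E^{1/2}$.

Let $\mathcal B$ be Bogovskii's right inverse of the divergence. On data of mean zero, it is bounded from $L^q$ to $W^{1,q}_0$ for $1<q<\infty$, and from $(H^1)^*$ to $L^2$ [GHH]. By (6.1), the field $\varphi=\mathcal B(\rho-\rho_*)$ satisfies

$$\|\varphi\|_\infty+\|\nabla\varphi\|_{L^\infty L^4}\le C\mathcal E^{1/4},\qquad\|\partial_t\varphi\|_2\le C\mathcal E^{1/2}.$$

It is admissible in (6.2), since $\rho\in L^{\beta+1}$. Apart from the pressure term, the largest resulting terms are bounded by

$$\|\rho u\|_2\|\partial_t\varphi\|_2,\qquad\|\rho u\|_2\|u\|_{L^2L^4}\|\nabla\varphi\|_{L^\infty L^4},\qquad\varepsilon\|\nabla\rho\|_2\|\nabla u\|_2\|\varphi\|_\infty .$$

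Each is at most $C\mathcal E$, as are the viscous, damping and force terms and $\rho_*\iint p$. Therefore $\iint p\rho\le C\mathcal E$, and so $\iint P\le C\mathcal E^{\beta/(\beta+1)}$. Moreover $\iint\rho|u|^2\le\|\rho u\|_2\|u\|_2\le C\mathcal E^{3/4}$.

Now (6.6) gives $\mathcal E\le C$. Consequently $\iint\rho^{\beta+1}\le C$ and, by (6.5), $\varepsilon\|\nabla\rho\|_2^2\le C$.

*Step 4: $\varepsilon\to0$.* Apply Lemma 5.1 along a subsequence, with

$$b=\rho_\varepsilon,\quad e=\varepsilon\nabla\rho_\varepsilon,\quad m=\beta,\quad s=\frac{2\beta}{\beta+1},\quad\alpha=\frac{\beta+1}\beta .$$

The condition on the exponents holds since $\beta>9/2$. The limit solves (1.1) with pressure $\overline p$. The continuity equation holds on $\mathbb R^3$ because of the Neumann condition in (6.1), and it is renormalized by (a). Integrating (5.1) over a period and letting $k\to\infty$ gives $\iint\rho\operatorname{div}u=0$.

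Put $G=\overline{\rho\operatorname{div}u}-\rho\operatorname{div}u$. By (6.5), $\iint G\le0$. For every test function $\chi\ge0$, Lemma 5.1 gives

$$\nu\iint\chi G=\lim\iint\chi\,(p(\rho_\varepsilon)-p(\rho))(\rho_\varepsilon-\rho)\ge\delta\limsup\iint\chi|\rho_\varepsilon-\rho|^{\beta+1}.$$

Thus $G\ge0$, hence $G=0$, and $\rho_\varepsilon\to\rho$ in measure. The $L^{\beta+1}$ bound gives convergence of $p$ and $P$ in $L^1$. The energy inequality passes to the limit as in Proposition 5.2. ∎

**Proof of Theorem 2.** Take the solutions of Proposition 6.1 with $\delta=1/n$. Each has bounded energy on $\mathbb R$. Theorem 1 was proved uniformly in $\delta$, so letting $s\to-\infty$ in it gives $E_n\le R^2$. Proposition 5.2 gives a renormalized weak solution with $\delta=0$. It is $T$-periodic and has mass $M$. ∎

**Proof of Theorem 3.** The set $\mathfrak A$ is nonempty by Theorem 2. By Theorem 1, every solution in its definition has $E\le R^2$. Proposition 5.2 with $\delta_n=0$ shows that $\mathfrak A$ is compact.

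Now take any solutions $(\rho_n,u_n)$ as in the statement, and any times $t_n\to\infty$. By Theorem 1, their shifts by $t_n$ have energy at most $R^2$ on $(\sqrt{E_0}-t_n,\infty)$. By Proposition 5.2, a subsequence of $(\rho_n,\rho_nu_n)(t_n)$ converges to a point of $\mathfrak A$. This proves the uniform attraction. ∎
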